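\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\bK}{\mathbf{K}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\pt}{\mathrm{pt}}
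\newcommand{\reg}{\mathrm{reg}}
\newcommand{\FP}{\mathrm{FP}_\infty}
\newcommand{\Cop}{{\mathcal{C}\mathrm{op}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Cons}{Cons}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Or}{Or}
\DeclareMathOperator{\trans}{trans}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}

\title[Smooth representations in arbitrary characteristic]{On the Farrell--Jones Conjecture for smooth representations of $p$-adic groups in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $K$-theoretic Farrell--Jones Conjecture for smooth representations of reductive $p$-adic groups, and of their closed subgroups, over every noetherian coefficient ring. Bartels and L\"uck proved it for uniformly regular rings containing $\QQ$. The new cases include integral coefficients, mod $\ell$ coefficients and mod $p$ coefficients. As an application, the Grothendieck group of smooth mod $p$ representations of $\GL_n(F)$ of type $\FP$ is free on the compact inductions of the Serre weights.
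\end{abstract}

\maketitle

\section{Introduction}

This paper computes the algebraic $K$-theory of smooth representations of $p$-adic groups, with no restriction on the characteristic of the coefficients.

A \emph{td-group} is a second countable, locally compact, totally disconnected Hausdorff group. We call it \emph{almost linear} if it has a proper continuous homomorphism to a finite product of groups $\GL_{n_i}(F_i)$, where the $F_i$ are non-archimedean local fields. Reductive groups over such fields are almost linear, and so are their finite coverings and closed subgroups.

Let $R$ be a left noetherian ring. A smooth representation of $G$ on an $R$-module is \emph{basic} if it is compactly induced from a representation of a compact open subgroup that is finitely generated over $R$. It is \emph{of type $\FP$} if it has a resolution, possibly infinite, by finite sums of basic representations. Let $\bK(G;R)$ be the non-connective $K$-theory spectrum of the exact category of representations of type $\FP$. Let $\Or_\Cop(G)$ be the category of $G$-sets $G/U$ with $U$ compact open.

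\begin{theorem}[Main result]\label{thm:main}
Let $G$ be an almost linear td-group and $R$ a left noetherian ring.
\begin{enumerate}
\item The assembly map
\[
\hocolim_{G/U\in\Or_\Cop(G)}\bK(U;R)\longrightarrow\bK(G;R)
\]
given by compact induction is an equivalence.
\item We have $K_n(G;R)=0$ for $n<0$, and
\[
\colim_{G/U\in\Or_\Cop(G)}K_0(U;R)\xrightarrow{\ \cong\ }K_0(G;R).
\]
\end{enumerate}
\end{theorem}

The homotopy groups of the source in (i) are the equivariant homology groups, in the sense of Davis--L\"uck~\cite{DL}, of the classifying space $E_\Cop(G)$ for the compact open subgroups. For reductive $G$ this space is the extended Bruhat--Tits building.

For complex coefficients, the formula for $K_0$ was studied by Dat, who proved it rationally~\cite{Dat00}. Bartels and L\"uck formulated (i) for Hecke algebras as the $\Cop$-Farrell--Jones Conjecture. They proved it for reductive $p$-adic groups and their closed subgroups when $R$ is uniformly regular and contains $\QQ$~\cite{BL1,BL2}. They also prove a version with a larger family of subgroups, which needs no regularity. Both versions concern projective modules over Hecke algebras.

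That framework does not describe the category of representations in the modular cases. If $R$ is a field of characteristic $\ell\ne p$, finitely generated representations can have infinite projective dimension. If $R$ has characteristic $p$, there is no $R$-valued Haar measure and the Hecke algebra is not available at all. This is the setting of the mod $p$ Langlands program~\cite{EGH}. To our knowledge the assembly problem was open in both cases.

Our choice of representations of type $\FP$ gives the expected category whenever there is one, see Section~\ref{sec:relations}. For regular $\QQ$-algebras it gives the $K$-theory of the Hecke algebra. For reductive groups in characteristic $\ell\neq p$ it gives all finitely generated representations. In characteristic $p$, and for $p$-adic Lie groups without $p$-torsion, it gives the perfect modules over Schneider's differential graded Hecke algebra. In characteristic $p$ the answer is very explicit.

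\begin{theorem}[Grothendieck groups in characteristic $p$]\label{thm:modp}
Let $F$ be a non-archimedean local field with ring of integers $\fo$ and residue field $\FF_q$ of characteristic $p$. Let $k$ be an algebraically closed field of characteristic $p$.
\begin{enumerate}
\item Let $G$ be the group of $F$-points of a connected reductive group. Then $K_0(G;k)$ is finitely generated. Its rank is the number of conjugacy classes of elements of $G$ of finite order prime to $p$.
\item The group $K_0(\GL_n(F);k)$ is free abelian of rank $q^{n-1}(q-1)$. The representations $\ind_{\GL_n(\fo)}^{\GL_n(F)}W$ form a basis, where $W$ runs through the Serre weights, that is, the irreducible $k$-representations of $\GL_n(\FF_q)$.
\end{enumerate}
\end{theorem}

Our proof follows the transfer argument that Enkelmann, L\"uck, Pieper, Ullmann and Winges give for $A$-theory~\cite[Sections~6 and~7]{ELPUW}. That argument descends from Farrell--Jones~\cite{FJ}, Bartels--L\"uck--Reich~\cite{BLR} and Wegner~\cite{Weg}. One crosses an object with a complex that models a compact contractible space, and then proves three things:
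\begin{itemize}
\item the result is finitely dominated;
\item forgetting the new coordinate returns the original object up to equivalence;
\item the obstruction to assembly vanishes in the target of the transfer.
\end{itemize}
The construction uses neither projective resolutions nor averaging, which is why it suits our problem.

We use the building of $\GL_n(F)$, compactified by lattices of smaller rank as in Werner~\cite{Wer}, and we record the new coordinate by a sheaf. In~\cite{ELPUW} the third step rests on homotopy coherent actions, metric estimates and a squeezing theorem. Here the action is strict and has finitely many orbits, so a localization sequence and an induction on $n$ suffice. The passage to parabolic subgroups through a compactified building is modelled on operator $K$-theory, see Kasparov--Skandalis~\cite{KaSk}. The idea of replacing controlled objects by sheaves comes from Efimov's work on $K$-theory of large categories~\cite{Efi} and work announced by Bartels, Efimov and Nikolaus; see also~\cite[Section~8]{MN}.

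\begin{remark}[Scope]
We make no claim about arbitrary td-groups, and we do not treat the central characters and twists allowed in~\cite{BL1}. If $R$ is uniformly regular and contains $\QQ$, our argument gives a different proof of the untwisted theorem of Bartels and L\"uck.
\end{remark}

Section~\ref{sec:assembly} constructs the assembly map and Section~\ref{sec:relations} identifies its target. Theorem~\ref{thm:modp} is deduced in Section~\ref{sec:applications}. Section~\ref{sec:inheritance} contains the formal properties of the obstruction. Section~\ref{sec:proof} reduces Theorem~\ref{thm:main} to the existence of the transfer, which is built in Section~\ref{sec:transfer}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{The assembly map}\label{sec:assembly}

\subsection{Conventions}
We fix a left noetherian ring $R$. We write $D^b$ for the bounded derived $\infty$-category and $\map$ for mapping spectra. Non-connective $K$-theory $\bK$ of small stable $\infty$-categories commutes with finite products and filtered colimits. It sends \emph{Karoubi sequences}, that is, Verdier sequences up to retracts, to fiber sequences~\cite{BGT}.

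A \emph{space} is a second countable topological space that is covered by spectral open subsets, and in which the intersection of two quasi-compact open sets is quasi-compact. Finite products and locally closed subsets of spaces are spaces. A \emph{td-space} is a space that is Hausdorff; these are the second countable, locally compact, totally disconnected Hausdorff spaces. Group actions and homomorphisms are continuous. If a td-group acts on a space, every quasi-compact open set has an open stabilizer.

We use three standard facts about a td-group $\Gamma$. Every compact subgroup lies in a compact open subgroup. The projection $\Gamma\to\Gamma/\Gamma'$ has local sections for every closed subgroup $\Gamma'$. A td-space with a transitive $\Gamma$-action is homeomorphic to the quotient of $\Gamma$ by a stabilizer.

\begin{definition}[Ind-noetherian categories]
Consider small stable $\infty$-categories with a bounded $t$-structure. The \emph{ind-noetherian} ones form the smallest class that contains those with noetherian heart and is closed under filtered colimits along $t$-exact functors.
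\end{definition}

Finite products commute with filtered colimits in each variable. Hence this class is closed under finite products, and therefore under direct sums.

\subsection{Smooth equivariant sheaves}
Let $\Gamma$ be a td-group and $Y$ a $\Gamma$-space. A $\Gamma$-equivariant sheaf of $R$-modules on $Y$ is \emph{smooth} if every section over a quasi-compact open set is fixed by an open subgroup. Equivalently, the action on its \'etal\'e space is continuous. The smooth sheaves form a Grothendieck abelian category $\Sh(\Gamma,Y)$, whose kernels and colimits are those of the underlying sheaves. For $Y=\pt$ this is the category of smooth representations.

For an open subgroup $\Gamma'\subseteq\Gamma$, restriction has the exact left adjoint
\[
\ind_{\Gamma'}^\Gamma A=\bigoplus_{\gamma\in\Gamma/\Gamma'}\gamma_*A .
\]
Let $O\subseteq Y$ be quasi-compact open, and let $R_O$ be the constant sheaf on $O$ extended by zero. If a compact open subgroup $U$ preserves $O$, then $\ind_U^\Gamma R_O$ corepresents the functor $A\mapsto A(O)^U$. We call these sheaves \emph{elementary}. They generate $\Sh(\Gamma,Y)$, even if $O$ is restricted to a given basis of quasi-compact open sets.

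\begin{lemma}\label{lem:compact}
Let $U$ be a compact td-group and $Y$ a $U$-space. Let $\Cons(U,Y)$ be the full subcategory of finitely presented objects of $\Sh(U,Y)$.
\begin{enumerate}
\item $\Cons(U,Y)$ is an abelian subcategory, and $\Sh(U,Y)=\Ind\Cons(U,Y)$.
\item $D^b\Cons(U,Y)$ is ind-noetherian. It is the full subcategory of $D^b\Sh(U,Y)$ of complexes with homology in $\Cons(U,Y)$.
\item For $A\in\Cons(U,Y)$ the functors $\Ext^n(A,-)$ commute with filtered colimits.
\end{enumerate}
\end{lemma}

\begin{proof}
Sections over a quasi-compact open set commute with filtered colimits. So do the invariants of a compact group in smooth representations. Hence elementary sheaves are finitely presented, and $\Sh(U,Y)=\Ind\Cons(U,Y)$. Moreover, $\Cons(U,Y)$ consists of the cokernels of maps between finite sums of elementary sheaves.

Suppose that $Y$ is quasi-compact. Any finite collection of quasi-compact open sets lies in a finite $U$-invariant lattice of such sets. So $Y$ is a cofiltered limit of finite $U$-spaces $Y_\lambda$, and every quasi-compact open set comes from some $Y_\lambda$. The category $\Cons(U,Y_\lambda)$ consists of the smooth sheaves with finitely generated stalks, so it is a noetherian abelian category.

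Pullback is exact. For a sheaf on $Y_\lambda$, the sections of its pullback to $Y$ over a quasi-compact open set are the colimit of the corresponding sections on the $Y_\mu$~\cite[Tag~0A37]{Stacks}. Using presentations, we conclude that
\[
\colim_\lambda\Cons(U,Y_\lambda)\longrightarrow\Sh(U,Y)
\]
is exact and fully faithful with image $\Cons(U,Y)$.

In general, $Y$ is the directed union of its invariant quasi-compact open sets $O$. Then $\Cons(U,Y)$ is the union of the categories $\Cons(U,O)$ under extension by zero. This proves (i). It also proves the first claim of (ii), because $D^b$ commutes with filtered colimits along exact functors. The remaining claims hold for every small abelian category inside its Ind-category~\cite[Section~15.3]{KS}.
\end{proof}

\begin{definition}
A sheaf in $\Sh(\Gamma,Y)$ is \emph{basic} if it has the form $\ind_U^\Gamma A$ with $U$ compact open and $A\in\Cons(U,Y)$. Let $\cC(\Gamma,Y)\subseteq D^b\Sh(\Gamma,Y)$ be the thick subcategory generated by the basic sheaves. Put $\cC(\Gamma)=\cC(\Gamma,\pt)$.
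\end{definition}

For compact $U$ we get $\cC(U,Y)=D^b\Cons(U,Y)$. Adjunction and Lemma~\ref{lem:compact}(iii) give
\begin{equation}\label{eq:small}
\colim_\lambda\map(A,B_\lambda)\xrightarrow{\ \simeq\ }\map\bigl(A,\colim_\lambda B_\lambda\bigr)
\end{equation}
for every $A\in\cC(\Gamma,Y)$ and every filtered diagram $(B_\lambda)$ in $\Sh(\Gamma,Y)$.

\begin{lemma}\label{lem:induction}
Let $\Gamma'\subseteq\Gamma$ be a closed subgroup and $Z$ a td-space with a $\Gamma'$-action. Restriction to $Z$ is an equivalence $\cC(\Gamma,\Gamma\times_{\Gamma'}Z)\simeq\cC(\Gamma',Z)$.
\end{lemma}

\begin{proof}
Restriction is an equivalence between the categories of smooth sheaves. Its inverse sends an \'etal\'e space $E$ to $\Gamma\times_{\Gamma'}E$, which is \'etal\'e because $\Gamma\to\Gamma/\Gamma'$ has local sections. It remains to compare basic sheaves.

Let $U\subseteq\Gamma$ be compact open. The $U$-orbits in $\Gamma/\Gamma'$ are open and closed. So every $A\in\Cons(U,\Gamma\times_{\Gamma'}Z)$ is a finite sum of objects supported over single orbits. Translating such an object and conjugating $U$ does not change the induced sheaf. We may therefore assume that $A$ is supported on $U\times_{U'}Z$, where $U'=U\cap\Gamma'$.

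The equivalence for $U'\subseteq U$ identifies $\Cons(U,U\times_{U'}Z)$ with $\Cons(U',Z)$. The sheaf $\ind_U^\Gamma A$ corresponds to $\ind_{U'}^{\Gamma'}(A|_Z)$, since both corepresent the same functor. Every basic sheaf for $\Gamma'$ arises in this way, because every compact open subgroup of $\Gamma'$ has finite index in some $U\cap\Gamma'$.
\end{proof}

\subsection{Functoriality}\label{subsec:functoriality}
Let $T$ be a discrete $\Gamma$-space. A sheaf on $T\times Y$ is a family $(A_t)_{t\in T}$ of sheaves on $Y$. A $\Gamma$-map $f\colon T\to T'$ induces the functor
\[
(f_!A)_{t'}=\bigoplus_{f(t)=t'}A_t .
\]
It is exact and commutes with induction. It sends $R_{\{t\}\times O}$ to $R_{\{f(t)\}\times O}$. Hence it preserves basic sheaves and induces $\cC(\Gamma,T\times Y)\to\cC(\Gamma,T'\times Y)$. The same reasoning applies to extension by zero from an invariant open set. It also applies to pullback along any $\Gamma$-map under which quasi-compact open sets have quasi-compact preimages.

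The canonical isomorphisms for iterated direct sums make the category of bounded complexes in $\Sh(\Gamma,T\times Y)$ a pseudofunctor of $T$. Every functor used below is defined on bounded complexes, preserves quasi-isomorphisms, and commutes with the direct sums defining $f_!$. It is therefore pseudonatural in $T$. Inverting quasi-isomorphisms yields functors and natural transformations with values in stable $\infty$-categories. This is what \emph{natural in $T$} will mean.

\subsection{The obstruction spectrum}
Fix a td-group $G$. Let $S=\coprod_UG/U$, where $U$ runs through the compact open subgroups. Let $S^{\bullet+1}$ be the simplicial $G$-set $[n]\mapsto S^{n+1}$. A \emph{group over $G$} is a td-group $\Gamma$ with a homomorphism $\Gamma\to G$, through which it acts on $S$.

\begin{definition}[Obstruction spectrum]
For a group $\Gamma$ over $G$ and a $\Gamma$-space $Y$ put
\[
\bQ(\Gamma,Y)=\cofib\Bigl(\bigl|\bK\cC(\Gamma,S^{\bullet+1}\times Y)\bigr|\longrightarrow\bK\cC(\Gamma,Y)\Bigr).
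\]
\end{definition}

The functor $T\mapsto\bK\cC(G,T)$ sends disjoint unions to sums. By Lemma~\ref{lem:induction} its value on $G/H$ is $\bK\cC(H)$, and maps of orbits act by conjugation and compact induction. The realization of $S^{\bullet+1}$ has compact open isotropy groups, and every compact open subgroup has a contractible fixed set. So it is a model for $E_\Cop(G)$. Thus $\bQ(G,\pt)$ is the cofiber of the assembly map
\begin{equation}\label{eq:assembly}
\hocolim_{G/U\in\Or_\Cop(G)}\bK\cC(U)\longrightarrow\bK\cC(G).
\end{equation}

\section{Relations between categories of representations}\label{sec:relations}

The next result identifies \eqref{eq:assembly} with the map in Theorem~\ref{thm:main}. Its proof adapts an argument of Kropholler~\cite{Kro} for discrete groups.

\begin{proposition}\label{prop:FP}
Let $G$ be almost linear. A smooth representation lies in $\cC(G)$ if and only if it is of type $\FP$. These representations form an idempotent complete exact category with bounded derived category $\cC(G)$. In particular, $\bK(G;R)=\bK\cC(G)$.
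\end{proposition}

\begin{proof}
Let $M$ be a representation in $\cC(G)$. By \eqref{eq:small} it is finitely generated, so it is a quotient of a finite sum of basic representations. The kernel lies in $\cC(G)$ again. Iterating shows that $M$ is of type $\FP$.

For the converse, call an object $A$ of $D^b\Sh(G,\pt)$ \emph{small} if it satisfies \eqref{eq:small}. The small objects form a thick subcategory containing $\cC(G)$. A representation $M$ of type $\FP$ is small, because $\Ext^n(M,-)$ is computed by a finite part of its resolution.

Call an object $N$ \emph{good} if every map from a small object to $N$ factors through an object of $\cC(G)$. Filtered colimits of finite sums of basic representations are good, and so are their shifts. Good objects are also closed under extensions. Indeed, let $N'\to N\to N''$ be a fiber sequence with good outer terms, and let $A\to N$ have small source. Factor $A\to N''$ through $C''\in\cC(G)$. The fiber $A'$ of $A\to C''$ is small, so the induced map $A'\to N'$ factors through some $C'\in\cC(G)$. Then $A\to N$ factors through the pushout $C'\amalg_{A'}A$, which is an extension of $C''$ by $C'$.

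Let $\GL_{n_i}(F_i)$ act on the product of its building with $\RR$, translating $\RR$ by the valuation of the determinant. The product of these spaces is a finite-dimensional contractible complex $E$, on which $G$ acts with compact open cell stabilizers. So $C_*(E)\otimes_\ZZ M$ is a finite resolution of $M$ by sums of representations induced from compact open subgroups. Its terms are good, and hence $M$ is good. If $M$ is of type $\FP$, its identity therefore factors through $\cC(G)$, and $M\in\cC(G)$.

It follows that representations of type $\FP$ are closed under extensions, retracts and kernels of epimorphisms. Let $N\to M$ be an epimorphism with $M$ of type $\FP$. Lifting generators gives a map $B\to N$ from a finite sum of basic representations such that $B\to M$ is onto. By Keller's criterion~\cite[Theorem~12.1]{Kel}, the bounded derived category of our exact category embeds fully faithfully in $D^b\Sh(G,\pt)$. It is idempotent complete~\cite{BS}, so its image is $\cC(G)$.
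\end{proof}

\begin{example}[Hecke algebras]
Let $R$ be regular and contain $\QQ$. Then group rings of finite groups over $R$ are regular. So every basic representation has a finite resolution by finitely generated projective modules over the Hecke algebra $\mathcal H(G;R)$. The basic representations $\ind_U^GR$ are projective generators. Hence $\bK(G;R)=\bK(\mathcal H(G;R))$.
\end{example}

\begin{example}[Finitely generated representations]\label{ex:ell}
Let $G$ be a reductive $p$-adic group and $R$ a commutative noetherian ring in which $p$ is invertible. By Dat--Helm--Kurinczuk--Moss~\cite{DHKM}, combined with~\cite{Dat09}, subrepresentations of finitely generated smooth representations are finitely generated. So the representations of type $\FP$ are exactly the finitely generated ones.
\end{example}

\begin{example}[Differential graded Hecke algebras]
Let $k$ be a field of characteristic $p$ and $G$ an almost linear $p$-adic Lie group without elements of order $p$. Schneider~\cite{Sch} shows that $\ind_I^Gk$ is a compact generator of the derived category of smooth representations, for every torsionfree open pro-$p$ subgroup $I$. Passing to pro-$p$ Sylow subgroups shows that each basic representation is a retract of a finite extension of such representations. Hence $\cC(G)$ is the category of compact objects. Thus $\bK(G;k)$ is the $K$-theory of Schneider's differential graded Hecke algebra.
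\end{example}

\section{Some applications to Grothendieck groups}\label{sec:applications}

In this section we assume Theorem~\ref{thm:main}. Its first consequence is a $p$-adic counterpart of Moody's induction theorem for virtually polycyclic groups~\cite{Moo}.

\begin{corollary}[Induction theorem]
Let $G$ be almost linear. Every representation of type $\FP$ can be built from finitely many basic representations by shifts and cones, without passing to direct summands. In the situation of Example~\ref{ex:ell}, this holds for every finitely generated smooth representation.
\end{corollary}

\begin{proof}
The triangulated subcategory generated by the basic representations is dense in $\cC(G)$. Its objects generate $K_0$ by Theorem~\ref{thm:main}(ii). A dense triangulated subcategory is determined by its image in $K_0$~\cite[Theorem~2.1]{Tho}, so it is all of $\cC(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:modp}]
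(i) For a subgroup $H\subseteq G$, let $H^\reg$ be the set of its elements of finite order prime to $p$. Let $c(H)$ be the set of $H$-conjugacy classes in $H^\reg$.

A compact open subgroup $U$ has an open normal pro-$p$ subgroup $N$, which acts trivially on irreducible smooth $k$-representations. By the Schur--Zassenhaus theorem, $c(U)$ is in bijection with the set of $p$-regular classes of $U/N$. So $K_0(U;k)$ is free of finite rank. Brauer characters $W\mapsto\chi_W$ identify $K_0(U;k)\otimes\CC$ with the space of functions on $c(U)$.

The group $G$ acts cocompactly on its extended building. Hence there are finitely many compact open subgroups such that every compact subgroup is conjugate into one of them. By Theorem~\ref{thm:main}(ii), $K_0(G;k)$ is finitely generated.

Every $u\in G^\reg$ is semisimple. Its centralizer has a reductive identity component, so $Z_G(u)$ is unimodular. We can therefore choose Haar measures $\nu_u$ on the groups $Z_G(u)$ compatibly with conjugation. Define isomorphisms
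\[
\beta_U\colon K_0(U;k)\otimes\CC\to\CC[c(U)],\qquad
[W]\mapsto\sum_{[u]\in c(U)}\frac{\chi_W(u)}{\nu_u(Z_U(u))}\,[u].
\]
For $U\subseteq U'$ and $s\in (U')^\reg$, the character of $\ind_U^{U'}W$ takes the value
\[
\sum_{[u]\in c(U),\ [u]\mapsto[s]}[Z_{U'}(u):Z_U(u)]\,\chi_W(u)
\]
at $s$. So $\beta$ turns induction into the map induced by $c(U)\to c(U')$. It also respects conjugation.

The colimit of the sets $c(U)$ over $\Or_\Cop(G)$ is $c(G)$. Indeed, every element of finite order lies in a compact open subgroup. If $u\in U$ and $gug^{-1}\in U'$, then both classes come from $U\cap g^{-1}U'g$. We obtain $K_0(G;k)\otimes\CC\cong\CC[c(G)]$.

(ii) Put $G=\GL_n(F)$ and $U_0=\GL_n(\fo)$. Every compact subgroup is conjugate into $U_0$. Hence the maps $K_0(U_0;k)\to K_0(G;k)$ and $c(U_0)\to c(G)$ are onto.

Suppose that $u,u'\in U_0^\reg$ have order $m$ and are conjugate in $G$. They make $\fo^n$ into two lattices over $\fo[t]/(t^m-1)$ that become isomorphic over $F$. This ring is a product of discrete valuation rings, so the lattices are isomorphic. Thus $u$ and $u'$ are conjugate in $U_0$, and $c(U_0)\to c(G)$ is bijective.

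By the proof of (i), the map $K_0(U_0;k)\to K_0(G;k)$ is bijective after tensoring with $\CC$. It is onto and has a free source, so it is bijective. The source is free on the Serre weights. Their number is the number $q^{n-1}(q-1)$ of semisimple classes of $\GL_n(\FF_q)$.
\end{proof}

\section{Inheritance properties of the obstruction spectrum}\label{sec:inheritance}

From now on $G$ is any td-group, unless we say otherwise.

\begin{theorem}[Inheritance properties]\label{thm:inheritance}
Let $\Gamma$ be a group over $G$.
\begin{enumerate}
\item If a closed subgroup $\Gamma'\subseteq\Gamma$ acts on a td-space $Z$, then
\[
\bQ(\Gamma,\Gamma\times_{\Gamma'}Z)\simeq\bQ(\Gamma',Z).
\]
\item If $O$ is an invariant open subset of a $\Gamma$-space $Y$, there is a fiber sequence
\[
\bQ(\Gamma,O)\to\bQ(\Gamma,Y)\to\bQ(\Gamma,Y\smallsetminus O).
\]
\item Let $\Gamma$ act on a td-space $Z$. Suppose that $\Gamma$ is a directed union of open subgroups that act properly on $Z$. Then $\bQ(\Gamma,Z)\simeq0$. Moreover, the standard $t$-structure restricts to $\cC(\Gamma,Z)$ and makes it ind-noetherian.
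\end{enumerate}
\end{theorem}

\subsection{Localization}

\begin{lemma}\label{lem:localization}
Let $j\colon O\to Y$ be the inclusion of an invariant open set and $i\colon C\to Y$ the inclusion of its complement. Then
\[
\cC(\Gamma,O)\xrightarrow{\ j_!\ }\cC(\Gamma,Y)\xrightarrow{\ i^*\ }\cC(\Gamma,C)
\]
is a Karoubi sequence.
\end{lemma}

\begin{proof}
The functors in the adjoint pairs $(j_!,j^*)$ and $(i^*,i_*)$ are exact and preserve smooth sheaves. So the adjunctions pass to derived categories. In particular $j_!$ is fully faithful. Clearly $i^*j_!=0$.

Let $B=\ind_U^\Gamma B_0$ be a basic sheaf on $Y$. Write $j^*B_0$ as a filtered colimit of objects of $\Cons(U,O)$. Applying $j_!\ind_U^\Gamma$ gives $j_!j^*B=\colim_\lambda B_\lambda$ with $B_\lambda\in j_!\cC(\Gamma,O)$. By \eqref{eq:small},
\[
\colim_\lambda\map(A,B_\lambda)\simeq\map(A,j_!j^*B)\qquad\text{for all }A\in\cC(\Gamma,Y).
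\]
If $A\in j_!\cC(\Gamma,O)$, the right side is $\map(A,B)$. So the ind-object $(B_\lambda)$ is the coreflection of $B$ into $\Ind(j_!\cC(\Gamma,O))$. For arbitrary $A\in\cC(\Gamma,Y)$, the mapping spectrum from $A$ to $B$ in the Verdier quotient is therefore
\[
\cofib\bigl(\map(A,j_!j^*B)\to\map(A,B)\bigr)\simeq\map(A,i_*i^*B)\simeq\map(i^*A,i^*B).
\]
Since the basic sheaves generate, the quotient embeds fully faithfully in $\cC(\Gamma,C)$.

Finally, let $A\in\Cons(U,C)$. Write $i_*A$ as a filtered colimit of objects $A_\lambda$ of $\Cons(U,Y)$. Then $A=\colim_\lambda i^*A_\lambda$. As $A$ is finitely presented, it is a retract of some $i^*A_\lambda$. So every basic sheaf on $C$ is a retract of an object in the image.
\end{proof}

\subsection{Open subgroups}
Let $Z$ be a td-space with a $\Gamma$-action. For an open subgroup $\Gamma'$ we identify $\cC(\Gamma',Z)$ with $\cC(\Gamma,\Gamma/\Gamma'\times Z)$. By Section~\ref{subsec:functoriality}, this is a functor of $\Gamma/\Gamma'$. Colimits of categories are taken in idempotent complete stable $\infty$-categories.

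\begin{lemma}\label{lem:open}\
\begin{enumerate}
\item If $\Gamma$ is the directed union of open subgroups $\Gamma_i$, then induction gives an equivalence $\colim_i\cC(\Gamma_i,Z)\simeq\cC(\Gamma,Z)$.
\item If $\Gamma^0\subseteq\Gamma$ is open and normal with torsionfree quotient $\Lambda$, then induction gives an equivalence $\cC(\Gamma^0,Z)_{h\Lambda}\simeq\cC(\Gamma,Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every compact open subgroup lies in some $\Gamma_i$, respectively in $\Gamma^0$. So both functors hit all basic sheaves. It remains to compare mapping spectra between basic sheaves $A$ and $B$.

(i) Let $A$ and $B$ be basic for $\Gamma_i$. As a $\Gamma_i$-sheaf, $\ind_{\Gamma_i}^\Gamma B$ is the union of the sheaves $\ind_{\Gamma_i}^{\Gamma_j}B$. Now apply adjunction and \eqref{eq:small}.

(ii) For any $\cD$ with a $\Lambda$-action we have $\Ind(\cD_{h\Lambda})\simeq\Ind(\cD)^{h\Lambda}$, and the canonical functor from $\Ind(\cD)$ is left adjoint to the forgetful functor. So the mapping spectrum between the images of $A$ and $B$ in $\cD_{h\Lambda}$ is $\bigoplus_{\lambda\in\Lambda}\map(A,\lambda B)$. By adjunction and \eqref{eq:small}, the natural map from this sum to $\map(\ind_{\Gamma^0}^\Gamma A,\ind_{\Gamma^0}^\Gamma B)$ is an equivalence.
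\end{proof}

\subsection{Proof of Theorem~\ref{thm:inheritance}}
For (i), apply Lemma~\ref{lem:induction} to the spaces $T\times Z$. For (ii), apply Lemma~\ref{lem:localization} to $T\times O\subseteq T\times Y$. In both cases the functors are natural in $T$.

For (iii), Lemma~\ref{lem:open}(i) gives $\bQ(\Gamma,Z)\simeq\colim_i\bQ(\Gamma_i,Z)$, and the induction functors are $t$-exact. So we may assume that $\Gamma$ acts properly.

Given $z\in Z$, choose a compact open subgroup $U$ containing its stabilizer. Let $N$ run through the $U$-invariant compact open neighborhoods of $Uz$. The sets
\[
\{\gamma\in\Gamma\smallsetminus U\mid\gamma N\cap N\ne\varnothing\}
\]
are compact and have empty intersection, so one of them is empty. For this $N$, the set $\Gamma N\cong\Gamma\times_UN$ is open and closed in $Z$. Countably many such sets cover $Z$. Removing from each one its predecessors gives a decomposition $Z=\coprod_m\Gamma\times_{U_m}Z_m$ with $U_m$ compact open. Lemma~\ref{lem:induction} yields
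\[
\cC(\Gamma,T\times Z)\simeq\bigoplus_m\cC(U_m,T\times Z_m),
\]
naturally in $T$. For $T=\pt$ the right side is ind-noetherian by Lemma~\ref{lem:compact}.

The image of $U_m$ in $G$ is compact, so it fixes a point of $S$. This point gives the augmented simplicial $U_m$-set $S^{\bullet+1}\to\pt$ an extra degeneracy. Hence $\bQ(U_m,Z_m)\simeq0$ for all $m$, and so $\bQ(\Gamma,Z)\simeq0$.\qed

\section{Proof of the main result}\label{sec:proof}

\subsection{Vanishing of Nil-terms}
We use the following known results about a small idempotent complete stable $\infty$-category $\cD$. Recall that a bounded $t$-structure forces idempotent completeness.

\begin{itemize}
\item[(K1)] If $\cD$ has a bounded $t$-structure with heart $\cD^\heartsuit$, then $K_n(\cD^\heartsuit)\cong K_n(\cD)$ for $n\ge0$ (Barwick~\cite{Bar}). If the heart is also noetherian, then $K_n(\cD)=0$ for $n<0$ (Antieau--Gepner--Heller~\cite{AGH}).

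\item[(K2)] Let $\phi$ be an automorphism of $\cD$. Let $\End_\phi(\cD)$ be the category of pairs $(x,f\colon x\to\phi x)$. Let $\Nil_\phi(\cD)$ be the thick subcategory generated by the pairs $(x,0)$, and let $\mathbf N_\phi$ be the cofiber of $\bK\cD\to\bK\Nil_\phi(\cD)$. Then the assembly map $(\bK\cD)_{h\ZZ}\to\bK(\cD_{h\ZZ})$ has cofiber $\Sigma\mathbf N_\phi\oplus\Sigma\mathbf N_{\phi^{-1}}$. This is the twisted Bass--Heller--Swan decomposition of Kirstein--Kremer~\cite{KK}.

\item[(K3)] If $\Lambda\cong\ZZ^r$ acts on $\cD$, then the assembly map for the functor $\Lambda/H\mapsto\bK(\cD_{hH})$ and the family of cyclic subgroups is an equivalence. This is the Farrell--Jones Conjecture for $\ZZ^r$ in the form proved by Bunke--Kasprowski--Winges~\cite{BKW}.
\end{itemize}

The next proof uses d\'evissage in the way Waldhausen does for regular coherent rings~\cite{Wal}.

\begin{proposition}\label{prop:regular}
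Let $\cD$ be ind-noetherian.
\begin{enumerate}
\item Let $\cE$ be a small stable $\infty$-category with a bounded $t$-structure and a conservative $t$-exact functor $\cE\to\cD$. Then $K_n(\cE)=0$ for $n<0$.
\item If $\Lambda\cong\ZZ^r$ acts on $\cD$ by $t$-exact functors, then $(\bK\cD)_{h\Lambda}\to\bK(\cD_{h\Lambda})$ is an equivalence.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Suppose that $\cD^\heartsuit$ is noetherian. The functor $\cE^\heartsuit\to\cD^\heartsuit$ is exact and conservative, so it preserves strictly increasing chains of subobjects. Hence $\cE^\heartsuit$ is noetherian and (K1) applies.

Now let $\cD=\colim_i\cD_i$ be a filtered colimit along $t$-exact functors, and assume the claim for each $\cD_i$. The pullback $\cE_i=\cE\times_\cD\cD_i$ has a bounded $t$-structure, and $\cE_i\to\cD_i$ is conservative and $t$-exact. Since $\cE=\colim_i\cE_i$, the claim follows for $\cD$.

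(ii) By (K3) and the Transitivity Principle for assembly maps~\cite{LR}, it suffices to treat the infinite cyclic subgroups of $\Lambda$. By (K2), we must show that $\bK\cD\to\bK\Nil_\phi(\cD)$ is an equivalence for every $t$-exact automorphism $\phi$.

The mapping spectrum from $(x,f)$ to $(y,g)$ in $\End_\phi(\cD)$ is the fiber of a map $\map(x,y)\to\map(x,\phi y)$. Also, $\phi$ commutes with truncations. So $\End_\phi(\cD)$ has a bounded $t$-structure for which the conservative forgetful functor to $\cD$ is $t$-exact. Its heart consists of the pairs $(x,f)$ with $x\in\cD^\heartsuit$.

Call such a pair nilpotent if some iterate $x\to\phi^mx$ of $f$ is zero. The nilpotent pairs form a Serre subcategory. The kernels of the iterates give each of them a finite filtration with quotients of the form $(y,0)$. Hence $\Nil_\phi(\cD)$ consists of the objects with nilpotent homology, and it inherits the $t$-structure. Quillen's d\'evissage theorem and (K1) show that $\bK\cD\to\bK\Nil_\phi(\cD)$ is an isomorphism in degrees $n\ge0$. In negative degrees both sides vanish by (i).
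\end{proof}

\subsection{The start of the induction}
We regard a product $G\times P$ as a group over $G$ by projection.

\begin{definition}
A td-group $P$ is \emph{tame} if $\bQ(G\times P,Z)\simeq0$ for every td-space $Z$ with a $(G\times P)$-action whose restriction to $G$ is proper.
\end{definition}

A td-group is \emph{locally elliptic} if it is a directed union of compact open subgroups. By a theorem of Platonov, this class is closed under extensions~\cite[Section~4.D]{CH}.

\begin{lemma}\label{lem:start}
Suppose that $P$ has an open normal locally elliptic subgroup $P^0$ with $\Lambda=P/P^0\cong\ZZ^r$. Then $P$ is tame.
\end{lemma}

\begin{proof}
Let $G$ act properly on $Z$, and let $T$ be a discrete $G$-space. For each compact open subgroup $P'\subseteq P^0$, the group $G\times P'$ acts properly on $T\times Z$. By Theorem~\ref{thm:inheritance}(iii), the category $\cC(G\times P^0,T\times Z)$ is ind-noetherian and $\bQ(G\times P^0,Z)\simeq0$. The action of $\Lambda$ on this category is $t$-exact. Proposition~\ref{prop:regular}(ii) and Lemma~\ref{lem:open}(ii) give equivalences
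\[
\bigl(\bK\cC(G\times P^0,T\times Z)\bigr)_{h\Lambda}\xrightarrow{\ \simeq\ }\bK\cC(G\times P,T\times Z),
\]
naturally in $T$. Homotopy orbits commute with realizations and cofibers. Therefore $\bQ(G\times P,Z)\simeq\bQ(G\times P^0,Z)_{h\Lambda}\simeq0$.
\end{proof}

\subsection{Reduction to the transfer}
The following proposition is proved in Section~\ref{sec:transfer}.

\begin{proposition}[The transfer]\label{prop:transfer}
Let $V\neq0$ be a finite-dimensional vector space over a non-archimedean local field. There is a spectral $\GL(V)$-space $Y$ with the following properties.
\begin{enumerate}
\item There are invariant open sets $\varnothing=O_0\subseteq\dots\subseteq O_s=Y$ and closed subgroups $B_j$ with $O_j\smallsetminus O_{j-1}\cong\GL(V)/B_j$. Each $B_j$ maps onto $\ZZ\times\GL(V'_j)$ with locally elliptic kernel, where $\dim V'_j<\dim V$.
\item Let $\Gamma$ be a group over $G$ with a homomorphism to $\GL(V)$, and let $Z$ be a td-space with a $\Gamma$-action. Then there are maps
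\[
\bQ(\Gamma,Z)\xrightarrow{\ \trans\ }\bQ(\Gamma,Z\times Y)\longrightarrow\bQ(\Gamma,Z)
\]
whose composite is an equivalence.
\end{enumerate}
\end{proposition}

\begin{theorem}\label{thm:tame}
Let $V_1,\dots,V_l$ be finite-dimensional vector spaces over non-archimedean local fields. Suppose that the td-group $P$ maps onto $\ZZ^r\times\prod_i\GL(V_i)$ with locally elliptic kernel. Then $P$ is tame.
\end{theorem}

\begin{proof}
We use induction on $\sum_i\dim V_i$. If this sum is zero, Lemma~\ref{lem:start} applies. Otherwise we may assume $V_1\ne0$. Apply Proposition~\ref{prop:transfer} to $V_1$, and let $P_j\subseteq P$ be the preimage of $B_j$. Then $P_j$ maps onto
\[
\ZZ^{r+1}\times\GL(V'_j)\times\prod_{i>1}\GL(V_i).
\]
The kernel is an extension of locally elliptic groups. So $P_j$ is tame by induction.

Let $Z$ be a td-space with a $(G\times P)$-action on which $G$ acts properly. Since $P\to\GL(V_1)$ is onto, we have $O_j\smallsetminus O_{j-1}\cong P/P_j$. Theorem~\ref{thm:inheritance}(i) gives
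\[
\bQ\bigl(G\times P,Z\times(O_j\smallsetminus O_{j-1})\bigr)\simeq\bQ(G\times P_j,Z)\simeq0 .
\]
Applying Theorem~\ref{thm:inheritance}(ii) repeatedly yields $\bQ(G\times P,Z\times Y)\simeq0$. By Proposition~\ref{prop:transfer}(ii), $\bQ(G\times P,Z)$ is a retract of this spectrum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a proper homomorphism $\rho\colon G\to P=\prod_i\GL_{n_i}(F_i)$. Let $G\times P$ act on $Z=P$ by $(g,h)z=\rho(g)zh^{-1}$. Then $G$ acts properly, so $\bQ(G\times P,Z)\simeq0$ by Theorem~\ref{thm:tame}.

The action of $G\times P$ is transitive. The stabilizer of $1$ is the graph of $\rho$, which projects isomorphically onto $G$. Theorem~\ref{thm:inheritance}(i) gives $\bQ(G,\pt)\simeq0$, so \eqref{eq:assembly} is an equivalence. Together with Proposition~\ref{prop:FP}, this proves (i).

For compact $U$ the spectrum $\bK\cC(U)$ is connective by (K1). A homotopy colimit of connective spectra is connective, and its $\pi_0$ is the colimit of the groups $\pi_0$. This proves (ii).
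\end{proof}

\begin{remark}[Adelic groups]
The map \eqref{eq:assembly} is also an equivalence if $G$ is a directed union of almost linear open subgroups $G_i$. Indeed, $\bQ(G,\pt)\simeq\colim_i\bQ(G_i,\pt)$ by Lemma~\ref{lem:open}(i), and $E_\Cop(G)$ restricts to a model for $E_\Cop(G_i)$. This covers the finite adelic points of every linear algebraic group over a global field.
\end{remark}

\section{Construction of the transfer}\label{sec:transfer}

It remains to prove Proposition~\ref{prop:transfer}. Let $V$ have dimension $n\ge1$ over the local field $F$. Let $\fo$ be the ring of integers and $\varpi$ a uniformizer. A \emph{lattice} is a finitely generated $\fo$-submodule of $V$ that spans $V$.

\subsection{The space of chains}
A \emph{chain} is a non-empty set $\sigma$ of non-zero finitely generated $\fo$-submodules of $V$ that is totally ordered by inclusion and satisfies $\varpi\sigma=\sigma$.

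If $M,M'\in\sigma$, then $\varpi^{j+1}M\subseteq M'\subseteq\varpi^jM$ for some $j$. So all members of $\sigma$ span the same subspace $V_\sigma$. Its dimension is the \emph{rank} of $\sigma$. It also follows that $\sigma$ is ordered like $\ZZ$ and contains at most $n$ homothety classes. We call these classes its \emph{vertices}.

Let $Y$ be the set of all chains. The chains of rank $n$ are the simplices of the Bruhat--Tits building $X$ of $V$, and faces correspond to subchains.

For a lattice $L$ and a non-zero finitely generated submodule $M$, put
\[
v_L(M)=\max\{j\in\ZZ\mid M\subseteq\varpi^jL\}.
\]
Then
\begin{equation}\label{eq:valuation}
v_L(\varpi M)=v_L(M)+1,\qquad v_L(M+M')=\min\{v_L(M),v_L(M')\}.
\end{equation}
For lattices $L$ and $L'$ define
\[
D(L,L')=\{\sigma\in Y\mid v_L(M)\le v_{L'}(M)\text{ for all }M\in\sigma\}.
\]
Equivalently, $\sigma\in D(L,L')$ if every member of $\sigma$ contained in $L$ is contained in $L'$. Finite intersections of these sets, including $Y$ itself, are called \emph{standard}.

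We give $Y$ the topology with the standard sets as a basis. The \emph{patch topology} is generated by the standard sets and their complements. The group $\GL(V)$ permutes the standard sets with open stabilizers, so it acts continuously for both topologies.

\begin{lemma}\label{lem:separation}
A chain $\sigma$ lies in every open neighborhood of a chain $\tau$ if and only if $\sigma\subseteq\tau$.
\end{lemma}

\begin{proof}
Standard sets are closed under passing to subchains, which gives one implication. For the other, let $M\in\sigma\smallsetminus\tau$. We use that a finitely generated submodule is the intersection of the lattices containing it.

Let $M'$ be the largest member of $\tau$ contained in $M$, or zero if there is none. Since $M'\ne M$, there is a lattice $L'\supseteq M'$ with $M\not\subseteq L'$. Let $M''$ be the smallest member of $\tau$ not contained in $L'$. Then $M''\not\subseteq M$, since otherwise $M''\subseteq M'\subseteq L'$. Choose a lattice $L\supseteq M$ with $M''\not\subseteq L$.

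A member of $\tau$ contained in $L$ is strictly smaller than $M''$, so it lies in $L'$. Thus $\tau\in D(L,L')$. The module $M$ shows that $\sigma\notin D(L,L')$.
\end{proof}

Fix a lattice $L_0$. The set of $\fo$-submodules of $L_0$ is profinite, being the limit of the finite sets of submodules of $L_0/\varpi^mL_0$. Let $\widetilde Y$ be the compact space of tuples $(M_1,\dots,M_n)$ of submodules of $L_0$ such that
\[
M_1\supseteq\dots\supseteq M_n\supseteq\varpi M_1\qquad\text{and}\qquad M_n\not\subseteq\varpi L_0 .
\]
Define $\theta\colon\widetilde Y\to Y$ by sending a tuple to the chain $\{\varpi^jM_i\}$. This map is onto: list the members $M$ of a chain with $v_{L_0}(M)=0$ in decreasing order, repeating some if necessary.

\begin{lemma}\label{lem:spectral}
The space $Y$ is spectral and the standard sets are quasi-compact. Its constructible topology is the patch topology, for which $\theta$ is a quotient map.
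\end{lemma}

\begin{proof}
Consider the submodules $M\subseteq L_0$ with $M\not\subseteq\varpi L_0$. On these, $v_L$ is bounded, and each condition $M\subseteq\varpi^jL$ depends only on $M+\varpi^mL_0$ for large $m$. So $v_L$ is locally constant. Hence $\theta$ is continuous for the patch topology, which is therefore quasi-compact.

By Lemma~\ref{lem:separation}, the standard sets separate points. So the patch topology is Hausdorff and $\theta$ is a quotient map. Now apply Hochster's criterion~\cite[Proposition~7]{Hoc}: a separating family of clopen sets in a compact Hausdorff space generates a spectral topology, whose constructible topology is the given one. The standard sets are compact in the patch topology, hence quasi-compact in $Y$.
\end{proof}

\subsection{Orbits and stabilizers}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}(i)]
Let $(M_1,\dots,M_n)\in\widetilde Y$. Choosing a basis of $M_1$ adapted to the flag in $M_1/\varpi M_1$ shows that the orbit of the associated chain is determined by its rank and the lengths of the modules $M_i/M_{i+1}$. In particular there are finitely many orbits.

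Enumerate the orbits as $Y_1,\dots,Y_s$, first by decreasing rank and then by increasing number of vertices. Put $O_j=Y_1\cup\dots\cup Y_j$.

A submodule $M\subseteq L_0$ of rank $d$ has elementary divisors $\varpi^{a_1},\dots,\varpi^{a_d}$. The module $M+\varpi^mL_0$ determines those with $a_i<m$. So every submodule near $M$ has either larger rank or the same elementary divisors. For nested submodules of equal rank, the elementary divisors determine the length of the quotient. Hence every point of $\widetilde Y$ near a given one either has larger rank or maps to the same orbit. It follows that $\theta^{-1}(O_j)$ is open, so $O_j$ is open in the patch topology.

A proper subchain has the same rank and fewer vertices. By Lemma~\ref{lem:separation}, $O_j$ is therefore stable under generization. A subset of a spectral space that is patch open and stable under generization is open~\cite[Tag~0903]{Stacks}. So $O_j$ is open in $Y$.

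The orbit $Y_j$ is open in the spectral space $Y\smallsetminus O_{j-1}$ and contains no non-trivial specializations. Its quasi-compact open subsets are thus Hausdorff~\cite[Tag~0905]{Stacks}, so its topology agrees with the patch topology. Hence $Y_j$ is a td-space, and $Y_j\cong\GL(V)/B_j$ for the stabilizer $B_j$ of a chain $\sigma\in Y_j$.

The group $B_j$ preserves $V_\sigma$ and acts on the ordered set $\sigma\cong\ZZ$ by translations. The scalar $\varpi$ acts non-trivially, so the group of these translations is infinite cyclic. Block diagonal matrices show that the resulting homomorphism
\[
B_j\longrightarrow\ZZ\times\GL(V/V_\sigma)
\]
is onto. Its kernel is an extension of a compact subgroup of $\GL(V_\sigma)$ by the additive group $\Hom(V/V_\sigma,V_\sigma)$, so it is locally elliptic. Take $V'_j=V/V_\sigma$.
\end{proof}

\subsection{Local contractibility}
For a standard set $D$, the simplices of $X$ that lie in $D$ form a subcomplex $X_D$. The following lemma is a form of the known contractibility of convex sets of lattices, compare Faltings~\cite{Fal}. We include the proof.

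\begin{lemma}\label{lem:contractible}
For every standard set $D$, the complex $X_D$ is empty or contractible. In particular $X$ is contractible.
\end{lemma}

\begin{proof}
Let $\cM$ be the set of lattices that satisfy the inequalities defining $D$. Then $X_D$ is the full subcomplex spanned by their classes. By \eqref{eq:valuation}, $\cM$ is closed under sums and under multiplication by $\varpi^{\pm1}$.

Fix $M_0\in\cM$. Represent each vertex of $X_D$ by the lattice $M$ with $v_{M_0}(M)=0$. The vertices of any simplex can then be listed as $M_1\supseteq\dots\supseteq M_d$ with $M_d\supseteq\varpi M_1$. For $j\ge0$ put $f_j(M)=M+\varpi^jM_0\in\cM$. For $1\le i\le d$ we have
\[
f_j(M_1)\supseteq\dots\supseteq f_j(M_i)\supseteq f_{j+1}(M_i)\supseteq\dots\supseteq f_{j+1}(M_d)\supseteq\varpi f_j(M_1),
\]
so these lattices span a simplex. Thus each $f_j$ is a simplicial self-map of $X_D$. The usual triangulation of $X_D\times[0,1]$ gives a homotopy from $f_j$ to $f_{j+1}$.

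The map $f_0$ is constant. On any finite subcomplex, $f_j$ is the inclusion for large $j$. So the inclusion of every finite subcomplex is null-homotopic.
\end{proof}

\subsection{The transfer and its left inverse}
Let $\Gamma$ and $Z$ be as in Proposition~\ref{prop:transfer}(ii). Since $Y$ is quasi-compact, pullback along $Z\times Y\to Z$ defines a functor
\[
\trans\colon\cC(\Gamma,Z)\longrightarrow\cC(\Gamma,Z\times Y).
\]

To go back, let $A\in\Sh(\Gamma,Z\times Y)$. For a simplex $\sigma$ of $X$, let $A_\sigma$ be the restriction of $A$ to $Z\times\{\sigma\}$. If $\tau$ is a face of $\sigma$, every neighborhood of $\sigma$ in $Y$ contains $\tau$. This gives a map $A_\sigma\to A_\tau$ of sheaves on $Z$, compatibly with composition and with the action of $\Gamma$. Let $C_*(A)$ be the simplicial chain complex of $X$ with these coefficients:
\[
C_d(A)=\bigoplus_{\dim\sigma=d}A_\sigma\otimes_\ZZ\mathrm{or}(\sigma),\qquad0\le d\le n-1 .
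\]
Here $\mathrm{or}(\sigma)$ is the orientation module. Simplices have open stabilizers, so $C_d(A)$ lies in $\Sh(\Gamma,Z)$.

Each functor $C_d$ is exact and preserves direct sums, and $C_*$ commutes with induction from open subgroups. Taking total complexes gives an exact functor
\[
C_*\colon D^b\Sh(\Gamma,Z\times Y)\longrightarrow D^b\Sh(\Gamma,Z).
\]
Its composite with the transfer crosses an object with the building:
\begin{equation}\label{eq:section}
C_*(\trans B)=B\otimes_\ZZ C_*(X;\ZZ)\xrightarrow{\ \simeq\ }B .
\end{equation}
The arrow is the augmentation, which is an equivalence by Lemma~\ref{lem:contractible}.

\subsection{Finite domination}

\begin{lemma}\label{lem:finite}
The functor $C_*$ sends $\cC(\Gamma,Z\times Y)$ into $\cC(\Gamma,Z)$.
\end{lemma}

\begin{proof}
Let $U\subseteq\Gamma$ be compact open and $A\in\Cons(U,Z\times Y)$. Since $C_*$ commutes with induction, it suffices to show that the bounded complex $C_*(A)$ has homology in $\Cons(U,Z)$.

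The sets $O\times D$, with $O\subseteq Z$ compact open and $D$ standard, form a basis of $Z\times Y$. By Lemma~\ref{lem:compact}(i), $A$ has a resolution $\cdots\to E_1\to E_0\to A$ in which each $E_m$ is a finite sum of sheaves $\ind_{U'}^UR_{O\times D}$. We have
\[
C_*\bigl(\ind_{U'}^UR_{O\times D}\bigr)=\ind_{U'}^U\bigl(R_O\otimes_\ZZ C_*(X_D;\ZZ)\bigr).
\]
By Lemma~\ref{lem:contractible}, this complex is zero or is a resolution of $\ind_{U'}^UR_O$.

So the homology of $C_*(E_m)$ is concentrated in degree zero and lies in $\Cons(U,Z)$. The first quadrant double complex $C_*(E_\bullet)$ now shows that $C_*(A)$ has the same homology as the complex $H_0C_*(E_\bullet)$. The latter is a complex in the abelian subcategory $\Cons(U,Z)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}(ii)]
Apply the constructions above to $T\times Z$, where $T$ is a discrete $G$-space. By Lemma~\ref{lem:finite} we obtain exact functors
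\[
\cC(\Gamma,T\times Z)\xrightarrow{\ \trans\ }\cC(\Gamma,T\times Z\times Y)\xrightarrow{\ C_*\ }\cC(\Gamma,T\times Z).
\]
Both act separately over each $t\in T$ and preserve direct sums, so they are natural in $T$. Their composite is an equivalence by \eqref{eq:section}. Applying $\bK$ and evaluating on $S^{\bullet+1}\to\pt$ gives the required maps of obstruction spectra.
\end{proof}

\end{document}
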